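# A convergent Lagrange–Galerkin scheme for the compressible Navier–Stokes equations with physical adiabatic exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Convergence of a fully discrete scheme to weak solutions of the time-dependent isentropic compressible Navier–Stokes equations has been known in three dimensions only for adiabatic exponents $\gamma>3$. We prove it for $\gamma>27/22\approx1.23$ in three dimensions and for $\gamma>1$ in two. The data have arbitrary finite energy, vacuum is allowed, and the boundary condition is no-slip. The scheme transports mass and momentum by the Jacobian multiplication technique of mass-preserving Lagrange–Galerkin methods.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, be a bounded Lipschitz polytope, and let $Q=(0,T)\times\Omega$. We consider

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}S(\nabla u),\qquad u|_{\partial\Omega}=0 .
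$$

Here $p(\rho)=\rho^\gamma$ and $S(M)=\mu(M+M^T)+\lambda(\operatorname{tr}M)I$, with $\mu>0$ and $\nu:=2\mu+\lambda>0$. The form $a(u,v)=\int S(\nabla u):\nabla v$ is coercive on $H^1_0$. Put $H(\rho)=\rho^\gamma/(\gamma-1)$. The data satisfy $\rho_0\ge0$, $m_0=0$ where $\rho_0=0$, and

$$
\mathcal E_0=\int_\Omega \frac{|m_0|^2}{2\rho_0}+H(\rho_0)<\infty .
$$

For a function $b$, write $P_b(\rho)=\rho b'(\rho)-b(\rho)$, so that $P_H=p$. A *weak solution* is a pair $0\le\rho\in L^\infty L^\gamma$, $u\in L^2H_0^1$ with the following properties.

1. The equation $\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+P_b(\rho)\operatorname{div}u=0$ holds with datum $b(\rho_0)$, against test functions in $C_c^\infty([0,T)\times\overline\Omega)$. This is required for $b(\rho)=\rho$ and for all $b\in C^1[0,\infty)$ with $b'$ compactly supported.
2. The momentum equation holds with datum $m_0$, against test functions in $C_c^\infty([0,T)\times\Omega)$.
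3. For a.e. $t$, $\int_\Omega(\frac12\rho|u|^2+H(\rho))(t)+\int_0^ta(u,u)\le\mathcal E_0$.

### Previous results

Karper [1] proved convergence of a finite element/upwind method to a weak solution for $d=3$ and $\gamma>3$; see also [2]. He noted that this range has no known physical application, and attributed the restriction to numerical diffusion. For physical exponents, the known convergence results are weaker or concern other problems:

- convergence to dissipative measure-valued solutions, and to a strong solution while one exists [3, 4];
- convergence for the stationary problem with $\gamma>3/2$ [5];
- convergence to weak solutions of the Navier–Stokes–Fourier system, assuming that the numerical solutions stay uniformly bounded [6].

Existence of weak solutions in three dimensions is due to Lions [7] for $\gamma\ge9/5$, and to Feireisl, Novotný and Petzeltová [8] for $\gamma>3/2$. Recently Hong, Peng and Zhu [10] reached $\gamma>4/3$ on the torus, and state an extension to smooth bounded domains in a remark. Liu and Zhang [11] reached $\gamma>9/8$ on $\mathbb R^3$. These constructions take successive limits, and remove an artificial pressure last. In a numerical scheme all errors must vanish in a single limit.

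### What is new

Theorem 1 gives convergence to a weak solution for $\gamma>27/22$ when $d=3$, and for all $\gamma>1$ when $d=2$. It covers monatomic gases ($5/3$), air ($7/5$), and the polyatomic values $4/3$ and $9/7$. There is no artificial pressure and no assumption on the discrete solutions. For $27/22<\gamma\le4/3$, even the existence of weak solutions with no-slip boundary conditions is, to my knowledge, new.

### Ideas and credit

The starting point is the key device of Futai, Kolbe, Notsu and Suzuki [12], due to Rui and Tabata [13]. For linear convection–diffusion, they replace the upwind value $w\circ X$, where $X=\mathrm{id}-\tau u$, by $(w\circ X)\det\nabla X$. We use its one-step form, with mass lumping as in [14]. The Jacobian factor makes $X$ an *exact transport map* between two densities. Monotonicity inequalities from optimal transport therefore apply to the discrete convection with no consistency error.

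Estimating the pressure with a barycentric transport field is the idea of [10], which builds on [15, 16]. We replace their fixed target measure by a density ceiling (compare [17]) imposed only on an interior set. The complement acts as a reservoir (compare [18]). The resulting field has small support, which both lowers the threshold for $\gamma$ and respects the boundary condition.

Numerical diffusion is handled in the effective viscous flux identity by a truncation in the spirit of [19, 20]. The last step follows Feireisl's method [8, 9]. No result of [10, 11] is used.

## 2. The scheme and the theorem

Take a shape-regular, quasi-uniform family of conforming simplicial meshes of size $h$. Let $\Psi_h$ be the continuous piecewise affine functions, with nodal basis $\varphi_i$ and nodal interpolation $I_h$. Put $\omega_i=\int\varphi_i$ and $(f,g)_h=\sum_i\omega_if_ig_i$. The $L^2$ product is $(\cdot,\cdot)$.

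Fix any $L>0$. Let $\tau=T/N$ satisfy $L\sqrt\tau\le1/2$, and set

$$
\mathcal U_h=\{v\in(\Psi_h\cap H_0^1)^d:\ \|\nabla v\|_\infty\le L\tau^{-1/2}\}.
$$

For $u^n\in\mathcal U_h$ and $s\in[0,1]$, let $X_s=\mathrm{id}-s\tau u^n$ and $J_s=\det\nabla X_s$. Write $X=X_1$ and $J=J_1$. The zero extension of $s\tau u^n$ is a contraction of $\mathbb R^d$. Hence $X_s$ is a bi-Lipschitz bijection of $\Omega$, with $J_s\ge2^{-d}$. Define

$$
\tilde w^n=(w^{n-1}\circ X)\,J,\qquad A^n=\int_0^1\operatorname{cof}\nabla X_s\,ds,\qquad D^n=\frac{1-J}{\tau}=A^n:\nabla u^n .
$$

The change of variables formula gives

$$
(\tilde w^n,v\circ X)=(w^{n-1},v).\tag{1}
$$

**The scheme.** Start from the nodal values $\rho_i^0=(\rho_0,\varphi_i)/\omega_i$ and $m_i^0=(m_0,\varphi_i)/\omega_i$. Put $u_i^0=m_i^0/\rho_i^0$, or $0$ if $\rho_i^0=0$. For $n\ge1$, find $\rho^n\in\Psi_h$ and $u^n\in\mathcal U_h$ such that

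$$
(\rho^n,v)_h=(\tilde\rho^n,v)\quad\forall v\in\Psi_h,\qquad\qquad \mathcal F^n(v-u^n)\ge0\quad\forall v\in\mathcal U_h .\tag{2}
$$

Here $m^n=I_h(\rho^nu^n)$, $p^n=I_hp(\rho^n)$, and

$$
\mathcal F^n(v)=\frac{(m^n,v)_h-(\tilde m^n,v)}{\tau}+a(u^n,v)-\int p^nA^n:\nabla v .
$$

The gradient bound keeps $X$ invertible. If $u^n$ does not attain the bound, the inequality in (2) is the equation $\mathcal F^n=0$. All integrands in (2) are polynomials on finitely many convex polytopes, so the integrals can be computed exactly.

Let $\mathcal E^n=\sum_i\omega_i\big(\frac12\rho_i^n|u_i^n|^2+H(\rho^n_i)\big)$ and $t^n=n\tau$. On $(t^{n-1},t^n]$, set $w_h=w^n$, $w_h^-=w^{n-1}$ and $D_\tau w_h=(w^n-w^{n-1})/\tau$.

**Theorem 1.**

(a) *For every $\gamma>1$, the scheme has a solution. Every solution satisfies*
$$\rho^n\ge0,\qquad \int\rho^n=\int\rho_0,\qquad \mathcal E^n+\tau a(u^n,u^n)\le\mathcal E^{n-1}\le\mathcal E_0 .$$

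(b) *Let $\gamma>27/22$ if $d=3$, and $\gamma>1$ if $d=2$. Let $h\to0$ with $c_1h\le\tau\le c_2h$, for arbitrary fixed $c_1,c_2>0$. Then every sequence of discrete solutions has a subsequence such that*
$$
\rho_h\to\rho\ \text{ and }\ m_h\to\rho u\ \text{ in }L^1(Q),\qquad u_h\rightharpoonup u\ \text{ in }L^2H_0^1,
$$
*and $p_h\to\rho^\gamma$ in $L^1((0,T)\times\Omega')$ for all $\Omega'\Subset\Omega$. The limit $(\rho,u)$ is a weak solution.*

No convergence rate or uniqueness is asserted. The range $1<\gamma\le27/22$ in three dimensions is not covered.

**Conventions.** Constants in $\lesssim$ are independent of $h$, $n$, and the parameters $K,\Lambda,R,\delta$ introduced below. "Locally" means on $(0,T)\times\Omega'$ for every $\Omega'\Subset\Omega$. On a cell, all normalized $L^s$ norms of an affine function are comparable to the largest modulus of its nodal values. We use this to turn nodal inequalities into norm inequalities. The gradient bound gives

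$$
|X_s-\mathrm{id}|+|\nabla X_s-I|+|J_s-1|+|A^n-I|\lesssim\sqrt\tau .\tag{3}
$$

## 3. Stability and oscillations at the mesh scale

In expressions with two indices, $i$ refers to time level $n$ and $j$ to level $n-1$. Put $\kappa_{ij}=\int\varphi_i(\varphi_j\circ X)J\ge0$. By (1) and (2),

$$
\sum_i\kappa_{ij}=\omega_j,\qquad \sum_j\kappa_{ij}=(J,\varphi_i),\qquad\sum_j\kappa_{ij}\rho_j=\omega_i\rho_i .\tag{4}
$$

For $b\in C^1[0,\infty)$, let $b^n=I_hb(\rho^n)$ and $d_b(s|r)=b(s)-b(r)-b'(r)(s-r)$. Multiply the identity $b(\rho_j)=d_b(\rho_j|\rho_i)+b'(\rho_i)\rho_j-P_b(\rho_i)$ by $\kappa_{ij}$ and sum over $j$. This gives an exact renormalized equation:

$$
\omega_ib(\rho_i)-(\tilde b^n,\varphi_i)+\tau P_b(\rho_i)(D^n,\varphi_i)=-\sum_j\kappa_{ij}\,d_b(\rho_j|\rho_i).\tag{5}
$$

**Proof of Theorem 1(a).** By (4), $\rho^n$ is an explicit continuous function of $u^n$. It is nonnegative and has the same mass as $\rho^{n-1}$. Thus (2) is a variational inequality for a continuous map on the compact convex set $\mathcal U_h$. It has a solution by Brouwer's theorem, applied to $u\mapsto\operatorname{proj}_{\mathcal U_h}(u-\mathcal F^n[u])$, where the functional $\mathcal F^n[u]$ is identified with a vector.

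Taking $v=0$ shows that $\ell^n:=-\mathcal F^n(u^n)\ge0$. By (4),

$$
(m^n,u^n)_h-(\tilde m^n,u^n)=\tfrac12\sum_{i,j}\kappa_{ij}\rho_j\big(|u_i|^2-|u_j|^2+|u_i-u_j|^2\big).
$$

Combine this with (5) for $b=H$, summed over $i$. The pressure terms cancel, and

$$
\mathcal E^n-\mathcal E^{n-1}+\tau a(u^n,u^n)+\sum_{i,j}\kappa_{ij}\Big[d_H(\rho_j|\rho_i)+\tfrac12\rho_j|u_i-u_j|^2\Big]+\tau\ell^n=0 .\tag{6}
$$

Finally, $\mathcal E^0\le\mathcal E_0$ by Jensen's inequality. ∎

From now on the hypotheses of (b) hold. By (6), $\rho_h$ is bounded in $L^\infty L^\gamma$, $u_h$ in $L^2H_0^1$, and $m_h$ in $L^\infty L^{\beta_0}$, where $\beta_0=2\gamma/(\gamma+1)>1$. Testing (2) with multiples of $\pm v$ gives

$$
|\mathcal F^n(v)|\lesssim\sqrt\tau\,\ell^n\|\nabla v\|_\infty\quad\forall v\in(\Psi_h\cap H^1_0)^d,\qquad\sum_n\tau\ell^n\le\mathcal E_0 .\tag{7}
$$

Let $\mathcal B$ be the set of $b\in C^2[0,\infty)$ with $b'$ compactly supported. Define

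$$
z^n=I_h(1+\rho^n)^{\gamma/2},\qquad \langle F\rangle=\sum_{i,j}\varphi_i\,(\varphi_j\circ X)\,F_{ij},\qquad \operatorname{osc}w^n=h|\nabla w^n|+|w^n-\tilde w^n| .
$$

At each point, $\langle\cdot\rangle$ is an average over independent indices $i$ and $j$. Also $\sum\kappa_{ij}F_{ij}=\int J\langle F\rangle$.

**Lemma 2.** *The following estimates hold.*

1. $\sum_n\int\langle(z_i-z_j)^2+\rho_j|u_i-u_j|^2\rangle\lesssim1$.
2. *Uniformly in $b\in\mathcal B$,* $\ \sum_n\sum_{i,j}\kappa_{ij}|d_b(\rho_j|\rho_i)|\lesssim\sup_s|b''(s)|(1+s)^{2-\gamma}$.
3. *For $w=\rho,p,m$, or a fixed $b\in\mathcal B$,* $\ \iint_Q\langle|w_i-w_j|\rangle+\operatorname{osc}w_h\lesssim\sqrt h$.
4. $\iint_Qp_h^{1+2/d}\lesssim h^{-1}$.
5. *Write $\tilde m^n=\tilde\rho^n(u^n+\xi^n)$. Then*
$$\sup_n\int\frac{|\tilde m^n|^2}{\tilde\rho^n}+\sum_n\int\tilde\rho^n|\xi^n|^2+\sum_n\tau\int\tilde\rho^n|u^n|^2\lesssim1.$$

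*Proof.* Let $b_0(s)=1/(1+s)$. Both $b_0$ and $P_{b_0}$ are bounded, and $|D^n|\lesssim|\nabla u^n|$. Hence (5) gives $\sum_n\sum\kappa_{ij}d_{b_0}\lesssim1$. For $H_1(s)=(1+s)^\gamma$ we have $H_1''\lesssim H''+b_0''$, so (6) gives $\sum_n\sum\kappa_{ij}d_{H_1}\lesssim1$. This proves item 2. By homogeneity and strict convexity of $t^\gamma$, we have $d_{H_1}(\rho_j|\rho_i)\gtrsim(z_i-z_j)^2$. Item 1 follows.

Since $\gamma>1$, we have $|\sqrt{1+\rho_i}-\sqrt{1+\rho_j}|\le|z_i-z_j|$. We also use

$$
|p_i-p_j|\le|z_i^2-z_j^2|,\qquad |m_i-m_j|\le\rho_j|u_i-u_j|+|\rho_i-\rho_j||u_i| .
$$

By (6), $\langle(1+\rho_i+\rho_j)|u_i|^2\rangle$ is bounded in $L^1(Q)$. Item 1 and Cauchy–Schwarz now give $\iint\langle|w_i-w_j|\rangle\lesssim\sqrt\tau$.

Differences of nodal values in one cell are estimated by the triangle inequality through the index $j$. Thus

$$
\int|h\nabla w^n|^s\lesssim\int\sum_{i,i'}\varphi_i\varphi_{i'}|w^n_i-w^n_{i'}|^s\lesssim\int\langle|w_i-w_j|^s\rangle,\qquad s=1,2 .
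$$

Moreover $|w^n-w^{n-1}\circ X|\le\langle|w_i-w_j|\rangle$. With (3), this proves item 3.

The case $s=2$, $w=z$ gives $\|\nabla z_h\|_{L^2(Q)}^2\lesssim1/h$. Since $z_h$ is bounded in $L^\infty L^2$, the Gagliardo–Nirenberg inequality gives $\iint z_h^{2+4/d}\lesssim1/h$. This proves item 4.

Finally, $\int|\tilde m^n|^2/\tilde\rho^n\le2\mathcal E_0$ by (1) and Jensen's inequality. Cauchy–Schwarz gives $\tilde\rho^n|\xi^n|^2\le J\langle\rho_j|u_i-u_j|^2\rangle$. Item 5 follows. ∎

The next lemma shows that the projection onto the mesh moves mass by much less than $h$ per step. We write $W_2$ for the quadratic Wasserstein distance between measures of equal mass. Densities are extended by zero outside $\Omega$.

**Lemma 3.** $\ \sum_nW_2(1+\tilde\rho^n,1+\rho^n)\lesssim\sqrt h$.

*Proof.* The probability measure $\mathsf m=\varphi_i\,dx/\omega_i$ satisfies $\operatorname{Var}_{\mathsf m}g\lesssim h^2\int|\nabla g|^2d\mathsf m$. To see this, compare $g(x)$ with $g((x+x_i)/2)$ along the segment towards the node $x_i$, on which $\varphi_i$ increases. Then apply the usual Poincaré inequality on the half-size star, where $\varphi_i\ge1/2$.

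Peyre's inequality [21] states that

$$W_2(\mathsf m,\mathsf n)\le2\sup\Big\{\int g\,d(\mathsf n-\mathsf m):\int|\nabla g|^2d\mathsf m\le1\Big\}.$$

Hence $W_2^2(F\mathsf m,\mathsf m)\lesssim h^2\operatorname{Var}_{\mathsf m}F$ for probability densities $F$.

Given such an $F$, put $c=\int(F-4)_+d\mathsf m$ and $F_1=\min(F,4)+c$. Moving the excess mass directly gives $W_2^2(F\mathsf m,F_1\mathsf m)\lesssim h^2c$. Both $c$ and $\operatorname{Var}_{\mathsf m}F_1$ are $\lesssim\int(\sqrt F-1)^2d\mathsf m$. Therefore

$$W_2^2(F\mathsf m,\mathsf m)\lesssim h^2\int(\sqrt F-1)^2d\mathsf m .$$

By (2), $F=(1+\tilde\rho^n)/(1+\rho_i)$ is a probability density for $\mathsf m$. Apply the last bound for each $i$ and add the transport plans:

$$
W_2^2(1+\tilde\rho^n,1+\rho^n)\lesssim h^2\sum_i\int\varphi_i\Big(\sqrt{1+\tilde\rho^n}-\sqrt{1+\rho_i}\Big)^2\lesssim h^2\int\big\langle(z_i-z_j)^2+\tau\rho_j\big\rangle .
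$$

The last step uses $\tilde\rho^n=\langle J\rho_j\rangle$, convexity of $s\mapsto(\sqrt s-c)^2$ for $c\ge0$, and (3). By Lemma 2, the sum over $n$ is $O(h^2)$. Cauchy–Schwarz over the $N\lesssim1/h$ steps finishes the proof. ∎

Let $\Pi$ be the Scott–Zhang operator [22]. It is local, preserves zero boundary values, and satisfies

$$
\|v-\Pi v\|_s+h\|\nabla\Pi v\|_s\lesssim h\|\nabla v\|_s,\qquad\|\Pi v\|_\infty\lesssim\|v\|_\infty,\qquad\|\nabla(v-\Pi v)\|_2\lesssim h\|\nabla^2v\|_2 .
$$

For $w,v\in\Psi_h$, the lumping error satisfies $|(w,v)_h-(w,v)|\lesssim h^2\int|\nabla w||\nabla v|$. Let $N_v$ be a $Ch$-neighbourhood of $\operatorname{supp}v$ in $\Omega$, and let $s'$ be the exponent conjugate to $s$. Then

$$
\big|(w^n,\Pi v)_h-(\tilde w^n,\Pi v)-(w^n-\tilde w^n,v)\big|\lesssim\tau\|\operatorname{osc}w^n\|_{L^s(N_v)}\|\nabla v\|_{s'} .\tag{8}
$$

If $v$ vanishes on $\partial\Omega$, then $(p^n,\operatorname{div}(\Pi v-v))=-(\nabla p^n,\Pi v-v)$. With (3), this gives

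$$
\Big|\int p^nA^n:\nabla\Pi v-(p^n,\operatorname{div}v)\Big|\lesssim\|\sqrt\tau\,p^n+\operatorname{osc}p^n\|_{L^s(N_v)}\|\nabla v\|_{s'} .\tag{9}
$$

## 4. A test field with small support

**Lemma 4.** *Let $G\Subset\Omega$ be open, $\Lambda>0$ and $K\ge2$. To every $0\le f\in L^1(\Omega)$ one can associate a Lipschitz gradient field $V=V[f]$ on $\mathbb R^d$ and an open set $E\subset G$ with the following properties. The constants depend only on $d$.*

(a) *$V=0$ outside $E$, and $-I\le\nabla V\le KI$.*

(b) *$\Lambda|E|\le\int_Ef$, $\ \|V\|_\infty\lesssim|E|^{1/d}$, and $\|\nabla V\|_2^2\lesssim K|E|$.*

(c) *For a.e. $x$ with $x+V(x)\in G$,*
$$d+\operatorname{div}V(x)\ge\tfrac14\min\{K,(f(x)/\Lambda)^{1/d}\}.$$

(d) *Let $\Gamma(dx,dx')$ be a coupling of $f$ and $f'$. Put $\Delta x=x-x'$ and $\Delta V=V[f](x)-V[f'](x')$. Then*
$$
\int(\Delta x-K^{-1}\Delta V)\cdot(\Delta x+\Delta V)\,d\Gamma\ge0 .\tag{10}
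$$
*Moreover, $\|V[f]-V[f']\|_{L^2(f\,dx)}\lesssim K\,W_2(f,f')$.*

*Proof.* **Construction.** Call a measure $\pi(dx,dy)$ admissible if it has finite second moments, its first marginal is $f\,dx$, and its second marginal $\eta$ satisfies $\eta|_G\le\Lambda\,dy$. There is no constraint outside $G$. Write $\pi=f(x)\,dx\,\pi_x(dy)$ and $V_\pi(x)=\int y\,d\pi_x-x$. Minimize

$$
\int|y-x|^2d\pi+K^{-1}\int|V_\pi|^2f\,dx .
$$

Admissible plans exist, since all mass can be sent to a point outside $G$. A minimizing sequence has bounded second moments. Along a subsequence the plans converge narrowly, and their fields $V_\pi$ converge weakly in $L^2(f\,dx)$ to the field of the limit plan. The constraint passes to the limit because $G$ is open. So there is a minimizer $\pi$.

Put $V=V_\pi$ and $Z=\mathrm{id}-V/K$. Differentiating along segments of admissible plans shows that

$$
\pi\ \text{ minimizes }\int|y-Z(x)|^2d\pi\ \text{ among admissible plans.}\tag{11}
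$$

Let $\hat\pi$ be the image of $\pi$ under $(x,y)\mapsto(Z(x),y)$. By gluing, $\hat\pi$ minimizes the quadratic cost among plans with its first marginal and the same ceiling.

Let $E$ be the largest open subset of $G$ on which $\eta=\Lambda\,dy$. Every neighbourhood of a point outside $E$ can receive additional mass. Consequently, for $(z_l,y_l)\in\operatorname{supp}\hat\pi$, $1\le l\le k$,

$$
\sum_{l=1}^k|z_l-y_l|^2\le\sum_{l=1}^k|z_l-y_{l+1}|^2\qquad\text{if }y_{k+1}=y_1\text{ or }y_{k+1}\notin E .\tag{12}
$$

Otherwise, redirecting a small mass from near $(z_l,y_l)$ to near $(z_l,y_{l+1})$, for every $l$, would respect the ceiling and lower the cost.

It follows that $\operatorname{supp}\hat\pi\cup\{(y,y):y\notin E\}$ is cyclically monotone: cut a cycle at its points of the second kind and apply (12) to each piece. By Rockafellar's theorem, this set lies in the graph of $\partial g$ for a proper, lower semicontinuous convex function $g$.

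Subdifferentials are closed and convex, so $x+V(x)\in\partial g(Z(x))$ for $f\,dx$-a.e. $x$. Equivalently,

$$
Z(x)=(I+K^{-1}\partial g)^{-1}\big((1+K^{-1})x\big),\qquad V=K(\mathrm{id}-Z).\tag{13}
$$

We use (13) to define $Z$ and $V$ on all of $\mathbb R^d$.

**(a).** The resolvent in (13) is the $1$-Lipschitz gradient of a convex function. Hence $0\le\nabla Z\le(1+K^{-1})I$, which gives the bounds on $\nabla V$. If $x\notin E$, then $x\in\partial g(x)$, so $Z(x)=x$.

**(b).** By (12) with $k=1$ and $y_2=z_1$, mass starting outside $E$ does not move. Therefore $\Lambda|E|=\eta(E)\le\int_Ef$.

Suppose $V(x)\ne0$, and choose $s$ with $|B_s|=2|E|$. There is a point $y\notin E$ within distance $s$ of $x+2sV(x)/|V(x)|$. Since $\mathrm{id}+V$ is monotone,

$$s|V(x)|\le V(x)\cdot(y-x)\le|y-x|^2\le9s^2 .$$

Next, (a) gives $|\nabla V|^2\lesssim1+K(d+\operatorname{div}V)$, and $\nabla V=0$ a.e. outside $E$. Since $\int\operatorname{div}V=0$, we have $\int_E(d+\operatorname{div}V)=d|E|$. This proves the last bound.

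**(c).** Let $x$ be a Lebesgue point of $f$ at which $V$ is differentiable. Let $M$ be the largest eigenvalue of $I+\nabla V(x)\ge0$, so that $d+\operatorname{div}V(x)\ge M$. We may assume $M\le K/2$. Then $\nabla Z(x)\ge I/2$.

By (13), the fibres of $Z$ are convex, and $\mathrm{id}+V$ maps the fibre $Z^{-1}(z)$ onto $\partial g(z)$. On $B_s(x)$ we have $|Z-Z(x)|\le3s/2$. On $\partial B_{4s}(x)$ we have $|Z-Z(x)|\ge2s-o(s)$. So for small $s$, every fibre meeting $B_s(x)$ lies in $B_{4s}(x)$.

Thus $\pi$ sends all mass in $B_s(x)$ into the ball of radius $(4M+o(1))s$ about $x+V(x)$. For small $s$ this ball lies in $G$. Letting $s\to0$, the ceiling gives $f(x)\le\Lambda(4M)^d$.

**(d).** Use primes for the objects belonging to $f'$. The plan $\int_{x'}\Gamma(dx,dx')\,\pi'_{x'}(dy)$ is admissible for $f$. By (11),

$$
\int|y|^2d\eta-2\int Z(x)\cdot(x+V(x))\,d\Gamma\le\int|y|^2d\eta'-2\int Z(x)\cdot(x'+V'(x'))\,d\Gamma .
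$$

Adding the symmetric inequality gives (10). It implies $\|\Delta V\|_{L^2(\Gamma)}\le(K+1)\|\Delta x\|_{L^2(\Gamma)}$. For the last assertion, take $\Gamma$ optimal and use that $V'$ is $K$-Lipschitz. ∎

## 5. Higher integrability of the density

**Proposition 5.** *The densities $\rho_h$ are locally bounded in $L^r$ for every $r<\gamma+3/11$ if $d=3$, and for every $r<\gamma+1/3$ if $d=2$.*

*Proof.* We prove the following implication.

> Suppose that $\rho_h$ is locally bounded in $L^r$, $r\ge1$, and that $\theta:=r/(1+dr)\le2\gamma/(3d)$. Then $\rho_h$ is locally bounded in $L^{r_1}$ for every $r_1<\gamma+\theta$.

This suffices. Start with $r=1$. If $d=2$, then $\theta=1/3\le\gamma/3$, and one step is enough. If $d=3$ and $1\le r\le3/2$, then

$$
\theta\le\frac3{11}<\frac{2\gamma}9,\qquad \gamma+\theta-r\ge\gamma-\frac{27}{22}>0 .
$$

So finitely many steps reach $r=3/2$, and one more gives the result.

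Fix open sets $\Omega'\Subset G\Subset\Omega$. Let $2\le K\le h^{-1/2}$ and $\Lambda=K^{1/r}$. Put $V^n=V[1+\rho^n]$, with associated set $E^n$, and $U^n=V[1+\tilde\rho^n]$. By Lemma 4(b) and Hölder's inequality,

$$|E^n|\lesssim\Lambda^{-1},\qquad |E^n|\le\Lambda^{-r}\int_G(1+\rho^n)^r .$$

Hence

$$
\|V^n\|_\infty\lesssim\Lambda^{-1/d},\qquad\sum_n\tau\|\nabla V^n\|_2^2\lesssim K\Lambda^{-r}=1 .\tag{14}
$$

Evaluate $\sum_n\tau\mathcal F^n(\Pi V^n)$. The viscous term is bounded by (14). Apply (7), then (8) and (9) with $s=1$, and Lemma 2(3). This gives

$$
\iint_Qp_h\operatorname{div}V_h\le\sum_n(m^n-\tilde m^n,V^n)+C(1+K\sqrt h).\tag{15}
$$

Put $\Delta^n=U^n-V^{n-1}\circ X$. By (1), the sum in (15) equals

$$
(m^N,V^N)-(m^0,V^0)-\sum_n(\tilde m^n,V^n-U^n)-\sum_n(\tilde m^n,\Delta^n).
$$

The first two terms are bounded by (14).

*The projection step.* By Lemmas 2(5), 4(d) and 3,

$$
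\sum_n|(\tilde m^n,V^n-U^n)|\lesssim K\sum_nW_2(1+\tilde\rho^n,1+\rho^n)\lesssim K\sqrt h .
$$

*The transport step.* By (1), the measure

$$(\mathrm{id},X)_\#(\tilde\rho^ndx)+(\mathrm{id},\mathrm{id})_\#(1_\Omega\,dx)$$

is a coupling of $1+\tilde\rho^n$ and $1+\rho^{n-1}$. On its first part, $\Delta x=\tau u^n$. On its second part the integrand in (10) is nonpositive, so that part can be dropped. Dividing by $(1-K^{-1})\tau$ gives

$$
\int\tilde\rho^nu^n\cdot\Delta^n\ge\frac1{K\tau}\int\tilde\rho^n|\Delta^n|^2-2\tau\int\tilde\rho^n|u^n|^2 .
$$

Since $\tilde m^n=\tilde\rho^n(u^n+\xi^n)$, Young's inequality and Lemma 2(5) yield

$$
-\sum_n(\tilde m^n,\Delta^n)\le2\sum_n\tau\int\tilde\rho^n|u^n|^2+\frac{K\tau}4\sum_n\int\tilde\rho^n|\xi^n|^2\lesssim1+K\tau .
$$

*The tail estimate.* We have $K\sqrt h\le1$ and $\iint p_h\lesssim1$, so

$$\iint_Qp_h\,(d+\operatorname{div}V_h)\lesssim1 .$$

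The integrand is nonnegative. By (14), there is $K_0$, independent of $h$, such that $x+V^n(x)\in G$ for $x\in\Omega'$ and $K\ge K_0$. Put $R=\Lambda K^d$, so that $K=R^\theta$. Lemma 4(c) gives

$$
\int_0^T\!\!\int_{\Omega'}p_h1_{\{\rho_h>R\}}\lesssim R^{-\theta}\tag{16}
$$

whenever $K_0\le R^\theta\le h^{-1/2}$.

If instead $R^\theta>h^{-1/2}$, use $p_h\ge\rho_h^\gamma$ and Lemma 2(4). The left side of (16) is then at most

$$CR^{-2\gamma/d}h^{-1}\le CR^{2\theta-2\gamma/d}\le CR^{-\theta}.$$

So (16) holds for all large $R$, uniformly in $h$. The set $\{\rho_h>R\}\cap((0,T)\times\Omega')$ therefore has measure $\lesssim R^{-\gamma-\theta}$, which proves the implication. ∎

In particular, $p_h$ is locally bounded in $L^s$ for some $s>1$. Moreover, there are exponents such that

$$
m_h,\ m_h^-\ \text{ are locally bounded in }L^\alpha L^\beta,\qquad 2<\alpha<\infty,\quad \frac{2d}{d+2}<\beta<2 .\tag{17}
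$$

For $d=2$, take $\beta=\beta_0$. For $d=3$, use the nodal identity $|m|=(\rho|u|^2)^{2/5}\rho^{3/5}|u|^{1/5}$ and Proposition 5 with some $r>3/2$. Hölder's inequality gives

$$
\frac1\alpha=\frac3{5r}+\frac1{10}<\frac12,\qquad\frac1\beta=\frac25+\frac3{5r}+\frac1{30}<\frac56 .
$$

The initial value is covered by the inverse estimate $\tau^{1/\alpha}\|m^0\|_\beta\lesssim h^{1/\alpha-3(1/\beta_0-1/\beta)_+}$. This is bounded after decreasing $(\alpha,\beta)$ towards $(2,6/5)$, because $\beta_0>1$.

Fix $\sigma$ with $2d/(d+2)<\sigma'<\beta$. Then $H_0^1$ embeds compactly in $L^\sigma$. Products of sequences bounded in $L^\alpha L^\beta$ and in $L^2L^\sigma$ are bounded in some $L^s$, $s>1$. Fix $q>1$ smaller than this exponent and the pressure exponent above, and such that $q'>2d$.

## 6. Consistency

**Lemma 6.** *The following equations hold.*

(a) *For $v\in C^2(\overline\Omega)$, $\ |(D_\tau\rho_h,v)-(m_h,\nabla v)|\le\varepsilon_h(t)\|v\|_{C^2}$, with $\varepsilon_h\to0$ in $L^1(0,T)$.*

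(b) *For $b\in\mathcal B$ and $v\in W^{1,\beta}\cap L^\infty(\Omega)$,*
$$
(D_\tau b_h,v)-(b_hu_h,\nabla v)+\int D_h\,I_h\big(P_b(\rho_h)\Pi v\big)=-\mathfrak d_h(v)+e_h(v).\tag{18}
$$
*Here $|e_h(v)|\le\varepsilon_h(t)\|\nabla v\|_\beta$ with $\varepsilon_h\to0$ in $L^{\alpha'}(0,T)$, and*
$$
|\mathfrak d_h(v)|\le M_h(t)\|v\|_\infty,\qquad\int_0^TM_h\lesssim\sup_s|b''(s)|(1+s)^{2-\gamma}.
$$
*If $b$ is convex, then $\mathfrak d_h(1)\ge0$.*

(c) *For $v\in W^{1,q'}$ supported in a fixed compact subset of $\Omega$,*
$$
(D_\tau m_h,v)-(m_h\otimes u_h,\nabla v)-(p_h,\operatorname{div}v)+a(u_h,\Pi v)=e_h(v),\tag{19}
$$
*where $|e_h(v)|\le\varepsilon_h(t)\|\nabla v\|_{q'}$ and $\varepsilon_h\to0$ in $L^1(0,T)$.*

*Proof.* (a) By (2), (8) and Lemma 2(3), the term $(\rho^n-\tilde\rho^n,v)/\tau$ is an admissible error. By (1) and Taylor's formula,

$$
\tau^{-1}(\tilde\rho^n-\rho^{n-1},v)=(\tilde\rho^nu^n,\nabla v)+O\Big(\tau\|v\|_{C^2}\int\tilde\rho^n|u^n|^2\Big).
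$$

By Lemma 2(3) and (5), the remainder is admissible and $\tilde\rho_hu_h-m_h\to0$ in $L^1(Q)$.

For (b) and (c), let $w=b$ or a component of $m$. Differentiate $\int w^{n-1}\,v\circ X_s^{-1}$ in $s$ and change variables. This gives

$$
(\tilde w^n-w^{n-1},v)=\tau(\Phi^n,\nabla v),\qquad\Phi^n=\int_0^1(w^{n-1}\circ X_s)\,J_s\,(\nabla X_s)^{-1}u^n\,ds .\tag{20}
$$

Almost everywhere,

$$
\sup_s|w^{n-1}\circ X_s-w^n|\le\langle|w_i-w_j|\rangle+|u^n|\int_0^1\tau|\nabla w^{n-1}|\circ X_s\,ds .
$$

By Lemma 2(3), the right side tends to zero in measure on $Q$; the first time interval can be ignored. With (3), we obtain

$$
w_h^--w_h\to0\quad\text{and}\quad F_h:=\operatorname{osc}w_h+|\Phi_h-w_hu_h|\to0\qquad\text{in measure.}\tag{21}
$$

(b) Here $F_h$ is bounded in $L^2L^\sigma$. Since $\alpha'<2$ and $\beta'<\sigma$, it tends to zero in $L^{\alpha'}L^{\beta'}$. Multiply (5) by $(\Pi v)_i/\tau$, sum over $i$, and use (8) and (20). This gives (18) with

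$$\mathfrak d_h(v)=\tau^{-1}\sum_{i,j}\kappa_{ij}d_b(\rho_j|\rho_i)(\Pi v)_i .$$

Lemma 2(2) gives the bound on $\mathfrak d_h$.

(c) Since $X_s\to\mathrm{id}$ uniformly, (17) shows that $F_h$ is locally bounded in some $L^s$ with $s>q$. The same holds for $\sqrt\tau\,p_h+h|\nabla p_h|$, which is the only part of the right side of (9) needed in its proof. Both tend to zero in measure, hence locally in $L^q$. By (7) and an inverse estimate,

$$|\mathcal F^n(\Pi v)|\lesssim h^{1/2-d/q'}\ell^n\|\nabla v\|_{q'} .$$

Now use (8), (9) and (20). ∎

## 7. Weak limits and the effective viscous flux

We pass to subsequences freely and denote weak limits by bars. Only countably many functions $b$ are needed.

By Lemma 6, the pairings of $\rho_h$, $m_h$ and $b_h$ with any $v\in C_c^\infty(\Omega)$ have uniformly bounded variation in time. Helly's theorem gives

$$
\rho_h(t)\rightharpoonup\rho(t),\qquad m_h(t)\rightharpoonup m(t),\qquad b_h(t)\rightharpoonup\bar b(t)\qquad\text{for every }t\in[0,T].
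$$

Also $u_h\rightharpoonup u$ in $L^2H^1_0$. The discrete initial values converge in $L^1$ to $\rho_0$, $m_0$ and $b(\rho_0)$. By Lemma 2(3), $b_h-b(\rho_h)$ and $p_h-p(\rho_h)$ tend to zero in $L^1(Q)$. Furthermore,

$$
|m_h-\rho_hu_h|\lesssim\sqrt h\,\rho_h,\qquad|D_h-\operatorname{div}u_h|\lesssim\sqrt h\,|\nabla u_h| .\tag{22}
$$

We use the following fact.

**(F)** *Let $f_h$ be bounded in $L^\infty L^1\cap L^2L^{\sigma'}$, with $f_h(t)\to f(t)$ in distributions for every $t$. Then $f_hu_h\to fu$ in distributions.*

Indeed, $f_h\to f$ in $L^2H^{-2}$ by compactness and dominated convergence. Since $L^{\sigma'}$ embeds compactly in $H^{-1}$, Ehrling's lemma gives convergence in $L^2H^{-1}$.

Thus $b_hu_h\rightharpoonup\bar bu$ in $L^2L^\sigma$, and $m_h\otimes u_h\rightharpoonup m\otimes u$ locally in $L^q$.

Let $T_1$ be smooth and concave, with $T_1(s)=s$ for $s\le1$ and $T_1(s)=2$ for $s\ge3$. Put $T_k(s)=kT_1(s/k)$. The energy bound gives

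$$
\sup_t\|\rho(t)-\overline{T_k}(t)\|_1\le Ck^{1-\gamma}.\tag{23}
$$

By (22), $\rho_hu_h$ is equi-integrable. Hence $\|m-\overline{T_k}u\|_{L^1(Q)}\to0$ as $k\to\infty$, and $m=\rho u$. Lemma 6 now gives the continuity equation, and the momentum equation with pressure $\bar p$, with their initial data.

**Proposition 7.** *For $b\in\mathcal B$, almost everywhere in $Q$,*
$$
\overline{pb}-\bar p\,\bar b=\nu\big(\overline{b\operatorname{div}u}-\bar b\operatorname{div}u\big).
$$

The classical proof tests (18) with $\Delta^{-1}\operatorname{div}m_h$. We have no uniform bound for that function, while the numerical defect $\mathfrak d_h$ is only bounded as a measure. Step 2 avoids this difficulty.

*Proof.* **Step 1: the potential.** Let $\mathcal A=\nabla\Delta^{-1}$ and $\mathcal R_{kl}=\partial_k\mathcal A_l$ on $\mathbb R^d$, acting on functions extended by zero. The $\mathcal R_{kl}$ are symmetric and bounded on $L^s$ for $1<s<\infty$. The operator $\mathcal A$ is antisymmetric, and compact from $L^1(\Omega)$ to $L^q(\Omega)$.

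Fix $\zeta\in C_c^\infty(\Omega)$. Put $\psi_h=\mathcal A\cdot(\zeta m_h)$ and $\psi=\mathcal A\cdot(\zeta m)$. By (17) and (21), $\psi_h$ and $\psi_h^-$ are bounded in $L^\alpha W^{1,\beta}$ and converge to $\psi$ in $L^1(Q)$. Also $\nabla\psi_h-\nabla\psi_h^-\to0$ in measure.

Test (19) with $v=-\zeta\mathcal Ag$, for $g\in L^{q'}(\Omega)$. Since $\mathcal R:S(\nabla w)=\nu\operatorname{div}w$, we obtain

$$
D_\tau\psi_h+\zeta(p_h-\nu\operatorname{div}u_h)=-\mathcal R:(\zeta m_h\otimes u_h)+L_h+Y_h+o_{L^1(Q)}(1),\tag{24}
$$

where

$$
\begin{aligned}
L_h&=\mathcal A\cdot\big[(m_h\otimes u_h+p_hI-S(\nabla u_h))\nabla\zeta\big]+\nu u_h\cdot\nabla\zeta-\mathcal R:S(u_h\otimes\nabla\zeta),\\
(Y_h,g)&=a\big(u_h,(\Pi-I)(\zeta\mathcal Ag)\big).
\end{aligned}
$$

Let $\chi\in C_c^\infty(Q)$. We have $L_h(t)\in c_h(t)\mathcal K$, where $\mathcal K$ is a fixed compact subset of $L^q(\Omega)$ and $c_h$ is bounded in $L^q(0,T)$. Since $b_h(t)\rightharpoonup\bar b(t)$ for every $t$, it follows that $\iint\chi b_hL_h\to\iint\chi\bar b\,\bar L$.

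The sequence $Y_h$ is bounded in $L^2(Q)$. For $g\in H_0^1$ it satisfies $|(Y_h,g)|\lesssim h\|\nabla u_h\|_2\|g\|_{H^1}$. The function $h\nabla b_h$ is bounded and tends to zero in $L^1(Q)$, hence in $L^2(Q)$. Therefore $Y_h\rightharpoonup0$ and $\iint\chi b_hY_h\to0$.

By (24), $D_\tau\psi_h$ is equi-integrable on $Q$, and

$$
\partial_t\psi+\zeta(\bar p-\nu\operatorname{div}u)=-\mathcal R:(\zeta m\otimes u)+\bar L,\qquad\partial_t\psi\in L^q(Q).\tag{25}
$$

**Step 2: truncation.** We claim that

$$
\iint\chi b_h(D_\tau\psi_h+u_h\cdot\nabla\psi_h)\to\iint\chi\bar b\,(\partial_t\psi+u\cdot\nabla\psi).\tag{26}
$$

Let $\hat\psi^n$ be the mean of $\psi$ over $(t^{n-1},t^n)$. On compact subintervals of $(0,T)$, we have $D_\tau\hat\psi_h\to\partial_t\psi$ in $L^1$, and $\hat\psi_h,\hat\psi_h^-\to\psi$ in $L^\alpha W^{1,\beta}$.

Put $y^n=\psi^n-\hat\psi^n$ and $\Theta(s)=\delta\tanh(s/\delta)$, with $0<\delta<1$. Then

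$$
D_\tau\Theta(y_h)=\vartheta_hD_\tau y_h,\qquad\vartheta_h=\int_0^1\Theta'\big(sy_h+(1-s)y_h^-\big)ds .
$$

At step $n$, test (18) with $\chi(t^{n-1})\Theta(y^{n-1})$. This function is bounded by $C\delta$, and its gradient is bounded in $L^\alpha L^\beta$. Write $\chi^-=\chi(t^{n-1})$ on $(t^{n-1},t^n]$. Summation by parts gives

$$
\Big|\iint\chi^-b_h\big(\vartheta_hD_\tau y_h+\Theta'(y_h^-)\,u_h\cdot\nabla y_h^-\big)\Big|\le C\delta+o(1).
$$

For fixed $\delta$, the factors $\vartheta_h$ and $\Theta'(y_h^-)$ lie in $[0,1]$ and tend to $1$ in measure. The sequences $D_\tau y_h$ and $u_h\cdot\nabla y_h^-$ are equi-integrable, so both factors can be replaced by $1$. Letting $h\to0$ and then $\delta\to0$ gives

$$\iint\chi b_h(D_\tau y_h+u_h\cdot\nabla y_h^-)\to0 .$$

The terms containing $\hat\psi$ converge to the right side of (26), as products of a weakly and a strongly convergent sequence. Finally, $u_h\cdot\nabla(\psi_h-\psi_h^-)$ is equi-integrable and tends to zero in measure. This proves (26).

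**Step 3: the commutator.** With summation over $k$ and $l$,

$$
\iint\chi b_h\big[u_h\cdot\nabla\psi_h-\mathcal R:(\zeta m_h\otimes u_h)\big]=\iint u_{h,l}\big[\chi b_h\mathcal R_{kl}(\zeta m_{h,k})-\zeta m_{h,k}\mathcal R_{kl}(\chi b_h)\big].
$$

We use the standard commutator lemma [8, 9]. If $f_h\rightharpoonup f$ in $L^{s_1}(\mathbb R^d)$ and $g_h\rightharpoonup g$ in $L^{s_2}(\mathbb R^d)$, with $s_1,s_2<\infty$ and $1/s=1/s_1+1/s_2<1$, then

$$f_h\mathcal R_{kl}g_h-g_h\mathcal R_{kl}f_h\rightharpoonup f\mathcal R_{kl}g-g\mathcal R_{kl}f\quad\text{in }L^s .$$

So the bracket on the right converges weakly for every $t$. It is bounded in $L^\infty L^1\cap L^2L^{\sigma'}$. By (F), the integral converges to the same expression in $\bar b$, $m$ and $u$.

Now add $u_h\cdot\nabla\psi_h$ to both sides of (24), multiply by $\chi b_h$, and pass to the limit. Compare with (25), treated in the same way with $u\cdot\nabla\psi$ and $\chi\bar b$. What remains is

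$$
\iint\chi\zeta\,\overline{b\,(p-\nu\operatorname{div}u)}=\iint\chi\zeta\,\bar b\,(\bar p-\nu\operatorname{div}u).
$$

Since $\chi$ and $\zeta$ are arbitrary, the proposition follows. ∎

## 8. Strong convergence and proof of Theorem 1(b)

In this section, constants are also independent of $k$.

**Step 1: the oscillations are bounded.** Put

$$
O_k=\overline{|T_k(\rho_h)-T_k(\rho)|^{\gamma+1}},\qquad C_k=\overline{T_k\operatorname{div}u}-\overline{T_k}\operatorname{div}u .
$$

We have $(p(s)-p(t))(T_k(s)-T_k(t))\ge|T_k(s)-T_k(t)|^{\gamma+1}$. Convexity and concavity give $\bar p\ge p(\rho)$ and $\overline{T_k}\le T_k(\rho)$. Hence Proposition 7 yields

$$
O_k\le\overline{pT_k}-\bar p\,\overline{T_k}=\nu C_k\quad\text{a.e. in }Q.\tag{27}
$$

Since $\gamma+1>2$,

$$
\iint C_k=\lim_h\iint(T_k(\rho_h)-T_k(\rho))\operatorname{div}(u_h-u)\lesssim\Big(\iint O_k\Big)^{1/(\gamma+1)}.
$$

Therefore $\iint O_k\lesssim1$. Thus $T_k(\rho)-\overline{T_k}$ is bounded in $L^{\gamma+1}(Q)$. By (23) it tends to zero in $L^1(Q)$, so

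$$
T_k(\rho)-\overline{T_k}\to0\quad\text{in }L^2(Q).\tag{28}
$$

**Step 2: the limit is renormalized.** Extend $f_k=\overline{T_k}$ by $T_k(\rho_0)$ for $t<0$, by $\overline{T_k}(T)$ for $t>T$, and by zero outside $\Omega$. Extend $\rho$ likewise, using $\rho_0$ and $\rho(T)$. Extend $u$ and $g_k=\overline{P_{T_k}(\rho_h)\operatorname{div}u_h}$ by zero outside $Q$. The limit of (18) is

$$
\partial_tf_k+\operatorname{div}(f_ku)+g_k=-\mathfrak d_k\quad\text{in }\mathcal D'(\mathbb R^{1+d}),
$$

where $\mathfrak d_k$ is a measure. Since $|T_k''|\lesssim k^{-1}1_{[k,3k]}$, Lemma 6(b) gives $\|\mathfrak d_k\|\lesssim k^{1-\gamma}$ in total variation.

Let $B\in C^1[0,\infty)$ with $B'=0$ on $[R,\infty)$. Mollify the equation in $t$ and $x$, and multiply by $B'$ of the mollified function. Remove first the mollification in time, then that in space. The DiPerna–Lions commutator [23] tends to zero in $L^1_{\rm loc}$, because $f_k$ is bounded and $u\in L^2H^1$. We obtain

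$$
\partial_tB(f_k)+\operatorname{div}(B(f_k)u)+P_B(f_k)\operatorname{div}u=-B'(f_k)g_k+\mathfrak d_k',\qquad\|\mathfrak d_k'\|\le\|B'\|_\infty\|\mathfrak d_k\| .
$$

We have $|P_{T_k}(\rho_h)|\le T_k(\rho_h)1_{\{\rho_h>k\}}$, which is $O(k^{1-\gamma})$ in $L^1(Q)$. On the set $\{f_k\le R\}$,

$$T_k(\rho_h)\le|T_k(\rho_h)-T_k(\rho)|+|T_k(\rho)-f_k|+R .$$

By Step 1, the upper limit as $h\to0$ of the $L^{\gamma+1}$ norm of the right side is bounded uniformly in $k$. Interpolation gives

$$
\|B'(f_k)g_k\|_{L^1}\le C_B\limsup_h\|P_{T_k}(\rho_h)\|_{L^2(Q\cap\{f_k\le R\})}\to0\qquad(k\to\infty).
$$

Letting $k\to\infty$ and using (23), we obtain the renormalized equation for $\rho$ on $\mathbb R^{1+d}$. This includes the initial condition, and it implies

$$
\int_\Omega B(\rho(T))-\int_\Omega B(\rho_0)+\iint_QP_B(\rho)\operatorname{div}u=0 .\tag{29}
$$

**Step 3: the oscillations vanish.** Let $P$ be smooth and nondecreasing, and constant near $0$ and near $\infty$. Then $b(s)=-s\int_s^\infty P(t)t^{-2}dt$ is convex, belongs to $\mathcal B$, and has $P_b=P$.

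Take $v=1$ in (18) and integrate in time. By convexity, $\liminf\int b_h(T)\ge\int b(\rho(T))$. Comparison with (29) gives

$$
\limsup_h\iint P(\rho_h)\operatorname{div}u_h\le\iint P(\rho)\operatorname{div}u .
$$

Each $T_k$ is a uniform limit of such functions $P$, so the inequality also holds for $P=T_k$. With (27) and (28),

$$
\iint O_k\le\nu\iint C_k\le\nu\iint\big(T_k(\rho)-\overline{T_k}\big)\operatorname{div}u\to0 .
$$

Since

$$\limsup_h\|\rho_h-\rho\|_{L^1(Q)}\lesssim\Big(\iint O_k\Big)^{1/(\gamma+1)}+k^{1-\gamma},$$

we conclude that $\rho_h\to\rho$ in $L^1(Q)$.

**Step 4: conclusion.** By Proposition 5 and Vitali's theorem, $p_h\to\rho^\gamma$ locally in $L^1$. Thus $\bar p=p(\rho)$ in the momentum equation.

Jensen's inequality gives $\int|m^n|^2/(2\rho^n)+H(\rho^n)\le\mathcal E^n$. The energy inequality then follows from (6) by weak lower semicontinuity. Hence $(\rho,u)$ is a weak solution.

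Finally, $m_h\cdot u_h\rightharpoonup\rho|u|^2$ locally in $L^q$. By (22), the local $L^2$ norms of $\sqrt{\rho_h}\,u_h$ converge to those of its weak limit $\sqrt\rho\,u$. This convergence is therefore strong, and $m_h\to\rho u$ locally in $L^1$. The bound in $L^\infty L^{\beta_0}$ extends the convergence to $L^1(Q)$. ∎
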